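\documentclass[10pt]{amsart}

\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
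\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Higher rank lattices are not automatic]{Irreducible lattices of higher rank are not automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no cocompact lattice in $\SL_n(\R)$, $n \ge 3$, is automatic. The same holds for every irreducible cocompact lattice in a semisimple Lie group of real rank at least two. The proof attaches a random walk to a suitable vertex of the word acceptor, and shows that its harmonic measure on the flag variety would have to be absolutely continuous, by measure rigidity, and cannot be, by the central limit theorem.
\end{abstract}

\maketitle

\section{Introduction}

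A finitely generated group is \emph{automatic} if its elements have normal forms which are recognized by a finite automaton, and such that the normal forms of neighboring elements stay uniformly close in the Cayley graph \cite{ECH}. The motivating examples are the fundamental groups of closed negatively curved manifolds. Many groups with weaker curvature properties have since been shown to be automatic, among them mapping class groups \cite{Mosher}, cocompactly cubulated groups \cite{NR}, and groups acting geometrically on Euclidean buildings \cite{GS, Swi}. The most classical nonpositively curved groups are missing from this list. In this paper we consider the question: \emph{Can an irreducible cocompact lattice in a Lie group of higher rank be automatic?}

The problem, whose basic case is $\SL_3(\R)$, goes back to the first years of the theory; see \cite{Farb}, and \cite{Rees} for a recent survey of the subject. The usual obstructions say nothing about it. A cocompact lattice is a CAT(0) group, so it has a bicombing by quasigeodesics, and it satisfies all the finiteness properties and isoperimetric inequalities which follow from a combing. Moreover, two closely related families \emph{are} automatic: products of cocompact lattices of rank one, and cocompact lattices in $\SL_n(\Q_p)$. A negative answer must therefore use both irreducibility and the fact that the ground field is $\R$. We prove the following.

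\begin{theorem} \label{T:intro}
Let $G$ be either
\begin{enumerate}
\item a cocompact lattice in $\SL_n(\R)$ with $n \ge 3$, or, more generally,
\item an irreducible cocompact lattice in a connected semisimple Lie group with finite center, no compact factors, and real rank at least $2$.
\end{enumerate}
Then $G$ is not automatic.
\end{theorem}

Our starting point is an idea of Gekhtman, Taylor and Tiozzo \cite{GTT}. To understand typical paths in a finite graph which parameterizes a group, they look at the loops based at one recurrent vertex. The successive returns to this vertex form a random walk, and a property which they call \emph{thickness} guarantees that the loops generate a large enough semigroup for the theory of random walks to apply. They use this to count loxodromic elements for a given graph. We use it to show that the graph does not exist.

\subsection{General framework and results} \label{S:framework}
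By arithmeticity it is enough to work in the following setting, which is fixed throughout Sections \ref{S:background}--\ref{S:singular}. Let $\bH$ be a connected semisimple algebraic group which is defined and almost simple over $\Q$, and suppose that $H = \bH(\R)$ has real rank $r \ge 1$. Let $G$ be a torsion-free subgroup of finite index in $\bH(\Z)$, and assume that $G \backslash H$ is compact. Let $X$ be the symmetric space of $H$, with basepoint $o$. We give $G$ the metric $d(g,h) = d_X(go,ho)$, which is bi-Lipschitz to any word metric.

An automatic structure on $G$ provides a finite directed graph $\Gamma$ with an initial vertex $v_0$, whose edges are labeled by elements of $G$ (see Section \ref{S:graphs}). We call $(G,\Gamma)$ an \define{automatic graph structure}. The \emph{value} $\ev(p) \in G$ of a path $p$ is the product of its labels, and $|p|$ is its number of edges. For a vertex $v$, let $E_v \subseteq G$ be the set of values of the paths from $v_0$ to $v$. As in \cite{GTT}, the \define{loop semigroup} $\Gamma_v$ is the set of values of the loops at $v$. A \emph{component} of $\Gamma$ is a strongly connected component.

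Thickness in \cite{GTT} means that $G = B\Gamma_v B$ for a finite set $B$. This is too much to ask in higher rank, and we use a local substitute.

\begin{definition}[Local thickness] \label{D:thick}
A vertex $v$, lying in the component $\cC$, is \define{locally thick} if there is $R_0$ such that for every integer $R \ge 1$ one can find $g \in G$ with the following properties:
\begin{enumerate}
\item every element of the ball $B(g,R)$ is within distance $R_0$ of $E_v$;
\item every path from $v_0$ to $v$ with value in $B(g,R)$ has at least $R$ edges, and its last $R$ edges lie in $\cC$.
\end{enumerate}
\end{definition}

A \emph{lift} of a path $p = e_1 \cdots e_t$ is a sequence $p(0), \dots, p(t)$ in $G$ such that $p(j) = p(j-1)\ev(e_j)$.

\begin{definition}[Bundles] \label{D:bundle}
Let $p$ be a path of length $t$ in $\cC$, and choose a lift of it. A \define{$D$-bundle of size $N$} around $p$ is a family of lifted paths $p_1, \dots, p_N$ of length $t$ in $\cC$ such that, at each time $0 \le j \le t$,
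\begin{enumerate}
\item $d(p_i(j), p(j)) \le D$ for all $i$;
\item no two of the $p_i$ are both at the same element of $G$ and at the same vertex of $\Gamma$.
\end{enumerate}
\end{definition}

Finally, the Markov chain of maximal entropy on $\cC$ has a first return measure $\mu$ at $v$, which drives a random walk on $\Gamma_v$ (Section \ref{S:markov}). Our main result is as follows.

\begin{theorem} \label{T:main}
Let $(G,\Gamma)$ be an automatic graph structure. Then $\Gamma$ has a locally thick vertex $v$. If $\cC$ is its component, then:
\begin{itemize}
\item[(i)] The loop semigroup $\Gamma_v$ is Zariski dense in $\bH$. In particular, the random walk driven by $\mu$ has a harmonic measure $\nu$ on the flag variety of $H$.
\item[(ii)] There is $c>0$ such that, for all large $D$, every path in $\cC$ has a $D$-bundle of size at least $cD^r$.
\item[(iii)] If $r \ge 2$, then $\nu$ is absolutely continuous with respect to Lebesgue measure.
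\item[(iv)] For any $r$, the measure $\nu$ is not absolutely continuous with respect to Lebesgue measure.
\end{itemize}
Consequently, $r = 1$.
\end{theorem}

Here is how the parts fit together. A typical bi-infinite path in $\cC$ follows a flat of $X$. By (ii), this flat is filled with positive density by parallel paths, and an entropy argument shows that these are typical too. This produces a measure on $G \backslash H$ which is invariant under the whole Weyl chamber flow, and (iii) follows from the measure classification of Einsiedler and Lindenstrauss \cite{EL}. It is this step that fails for products of rank one lattices. Statement (iv) comes from the central limit theorem, whose nondegeneracy fails over $\Q_p$.

\section{Applications} \label{S:appl}

\subsection{Cocompact lattices}
We first deduce Theorem \ref{T:intro} from Theorem \ref{T:main}.

\begin{proof}[Proof of Theorem \ref{T:intro}]
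Automaticity passes to subgroups of finite index \cite[Theorem 4.1.4]{ECH}. It also passes to quotients by finite normal subgroups, since the same language still has the fellow traveler property. By the arithmeticity theorem \cite[Chapter IX]{Margulis}, after dividing by a finite central subgroup and passing to a subgroup of finite index, our lattice becomes isomorphic to a group as in Section \ref{S:framework} with $r \ge 2$. Theorem \ref{T:main} shows that such a group is not automatic.
\end{proof}

Cocompact lattices of rank one are hyperbolic, hence automatic. So we obtain:

\begin{corollary}
Let $Y$ be a closed locally symmetric manifold of noncompact type, no finite cover of which is a Riemannian product. Then $\pi_1(Y)$ is automatic if and only if $Y$ has rank one.
\end{corollary}

\subsection{Arbitrary lattices}
For nonuniform lattices the answer was already known, for a coarse reason. Epstein and Thurston showed that automatic groups satisfy polynomial filling inequalities in every dimension, and that $\SL_n(\Z)$ does not when $n \ge 3$ \cite[Chapter 10]{ECH}. Leuzinger and Young \cite{LY} proved that every nonuniform irreducible lattice of higher rank has an exponential filling function in the dimension of the rank. Theorem \ref{T:intro} supplies the remaining case.

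\begin{corollary}
In a connected semisimple Lie group with finite center, no compact factors, and real rank at least $2$, no irreducible lattice is automatic.
\end{corollary}

\subsection{Quasi-isometries}
By \cite{KL, EF}, a finitely generated group quasi-isometric to an irreducible symmetric space of noncompact type and higher rank maps with finite kernel onto a cocompact lattice in its isometry group. Hence:

\begin{corollary}
No automatic group is quasi-isometric to an irreducible symmetric space of noncompact type and rank at least $2$.
\end{corollary}

\subsection{Previous results}
Leary and Minasyan \cite{LM} constructed CAT(0) groups which are not biautomatic, and Hughes and Valiunas \cite{HV} found one acting on the product of the hyperbolic plane and a tree. Their proofs rely on the two-sided fellow traveler property and on an infinite commensurated subgroup of infinite index, and we have neither at our disposal. In a different direction, Thompson's group $F$ has very recently been shown not to be automatic \cite{ThF}.

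Several ingredients of our proof are borrowed. Loop semigroups, their first return measures and thickness come from \cite{GTT}, which builds on the Markov chains of Calegari and Fujiwara \cite{CF}. Classes of fellow traveling rays in an automatic structure were studied by Neumann and Shapiro \cite{NS}. That a Lipschitz image of a maximal flat must pass close to the flat is a familiar principle from the study of quasiflats \cite{KL, EF}. Lemma \ref{L:gap} is a version of the divergence criterion of Dal'bo, Otal and Peign\'e \cite{DOP}. The opposition between integer word lengths and nonarithmetic geometric lengths, which underlies Section \ref{S:singular}, is also used in \cite{GMM} and \cite{HV}. The main new steps are the construction of bundles and their use to produce an invariant measure for the Weyl chamber flow.

We do not treat asynchronous automatic structures, nor reducible lattices with a factor of higher rank.

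\section{Background material} \label{S:background}

We write $C$ and $c$ for positive constants whose value may change from line to line.

\subsection{Graph structures} \label{S:graphs}
Suppose that $G$ is automatic. Then there is a regular language over a finite generating set which contains exactly one word for each element of $G$, and such that the words for adjacent elements synchronously fellow travel and have boundedly different lengths \cite[Theorems 2.3.5 and 2.5.1, Lemma 2.3.9]{ECH}. We obtain $\Gamma$ from a deterministic automaton for this language by deleting the states which lie on no accepting path. For a path $p$ and $j \le |p|$, let $p^{(j)}$ be $p$ with its last $j$ edges removed.

\begin{lemma} \label{L:graph}
There is $\Lambda \ge 1$ such that $d(1,\ev(e)) \le \Lambda$ for every edge $e$, and:
\begin{enumerate}
\item A path in $\Gamma$ is determined by its initial vertex, its terminal vertex and its value.
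\item If $p,q$ are paths from $v_0$ to the same vertex and $j \le \min(|p|,|q|)$, then
\[
d\big(\ev(p^{(j)}), \ev(q^{(j)})\big) \le \Lambda \, d(\ev(p),\ev(q)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Two paths with the same endpoints and value can be extended, by a common prefix and a common suffix, to accepting paths with the same value. These coincide, which gives (1). In (2) we may therefore assume $\ev(p) \ne \ev(q)$, so that $\delta = d(\ev(p),\ev(q))$ is bounded away from $0$. Append to $p$ and $q$ the same shortest path to an accepting state. The resulting words have values at word distance at most $C\delta$. So they $C\delta$-fellow travel and their lengths differ by at most $C\delta$, and (2) follows.
\end{proof}

\subsection{Markov chains} \label{S:markov}
Let $\cC$ be a component containing at least one edge, and let $\lambda$ be the Perron eigenvalue of its adjacency matrix, with positive right eigenvector $y$. Give an edge from $u$ to $u'$ the transition probability $y_{u'}/(\lambda y_u)$. The associated stationary Markov chain is a probability measure $\PP$ on the space $\Sigma$ of bi-infinite paths $\omega = (\omega_n)_{n \in \Z}$ in $\cC$. Here the edge $\omega_n$ is traversed between times $n-1$ and $n$. By Parry's theorem \cite{Parry}, $\PP$ has entropy $\log \lambda$, and every other shift-invariant probability measure on $\Sigma$ has smaller entropy.

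Fix a vertex $v$ of $\cC$. A nontrivial loop at $v$ is \emph{primitive} if it meets $v$ only at its ends. Almost every path visits $v$ infinitely often in both directions. Given that it is at $v$ at time $0$, it is a bi-infinite concatenation of independent primitive loops, and each of them equals $\gamma$ with probability
\[
\mu(\gamma) = \lambda^{-|\gamma|}.
\]
This is the \emph{first return measure} of \cite{GTT}. Since the chain is finite, $|\gamma|$ has a finite exponential moment under $\mu$. By Lemma \ref{L:graph}(1) we may identify loops at $v$ with their values, and regard $\mu$ as a measure on $G$. If $\gamma$ is a concatenation of $n$ primitive loops, then
\begin{equation} \label{E:free}
\mu^{*n}(\gamma) = \lambda^{-|\gamma|}.
\end{equation}

\subsection{Symmetric spaces}
We refer to \cite{Helgason, BQ} for the following standard facts. Let $K$ be the stabilizer of $o$, a maximal compact subgroup of $H$, and let $\Lie(H) = \mathfrak{k} \oplus \fp$ be the Cartan decomposition. Let $\fa \cong \R^r$ be a maximal abelian subspace of $\fp$, let $A = \exp \fa$, and let $M$ be the centralizer of $\fa$ in $K$. The maximal $\R$-split torus $\bA$ with Lie algebra $\fa$ satisfies $A \subseteq \bA(\R) \subseteq MA$. The \emph{flats} of $X$ are the sets $hF_0$, where $h \in H$ and $F_0 = Ao$.

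Choose a closed Weyl chamber $\fa^+$, and let $P = MAU$ be the corresponding minimal parabolic subgroup. The \emph{flag variety} is $\cF = H/P$, and $\Leb$ is its $K$-invariant probability measure. The pairs of \emph{opposite} flags form a Zariski open $H$-orbit in $\cF \times \cF$. We identify it with $H/MA$, in such a way that the second flag of $hMA$ is $hP$. The pair $hMA$ determines the flat $hF_0$.

Let $2\rho$ be the sum of the positive roots, with multiplicities $m_\alpha$. The Iwasawa cocycle $\sigma \colon H \times \cF \to \fa$ is defined by $hk \in K \exp(\sigma(h,kP)) U$ for $k \in K$. The Jacobian of $h$ at $\xi \in \cF$ with respect to $\Leb$ is $e^{-2\rho(\sigma(h,\xi))}$. The Cartan projection $\kappa(h) \in \fa^+$ is defined by $h \in K \exp(\kappa(h)) K$; it induces a $1$-Lipschitz map $\kappa \colon X \to \fa^+$. We will weight elements by
\[
\Delta(h) = e^{-2\rho(\kappa(h))},
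\]
and we write $\Delta(p) = \Delta(\ev(p))$ for a path $p$. Since $\rho$ is dominant,
\begin{equation} \label{E:supermult}
\Delta(gh) \ge \Delta(g)\Delta(h).
\end{equation}
In particular, multiplying $h$ on either side by a bounded element changes $\Delta(h)$ by a bounded factor.

The image under $\kappa$ of the volume of $X$ has density proportional to $\prod_{\alpha > 0} (\sinh \alpha)^{m_\alpha}$. As $Go$ is uniformly discrete, this gives
\begin{equation} \label{E:poly}
\sum_{g \in G, \ d(1,g) \le n} \Delta(g) \le C n^r \qquad \text{for } n \ge 1.
\end{equation}

\begin{lemma} \label{L:twopoints}
For every $R$ there is $C$ such that, for all $g \in H$, the set
\[
\{ h \in H : d(o,ho) \le R, \ d(go, hF_0) \le R \}
\]
has Haar measure at most $C\Delta(g)$.
\end{lemma}

\begin{proof}
Write $h = \exp(Y)k$, with $Y \in \fp$, $|Y| \le R$ and $k \in K$. It suffices to fix $Y$, set $x = \exp(-Y)go$, and show that the set of $k$ with $d(k^{-1}x, F_0) \le R$ has measure $\beta \le Ce^{-2\rho(\kappa(x))}$.

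Since $\kappa$ is $1$-Lipschitz, for such $k$ the point $k^{-1}x$ is within $2R$ of $\exp(w\kappa(x))o$ for some $w$ in the Weyl group. Let $S$ be the union of the balls of radius $2R+1$ around these finitely many points. For every $x' \in K \cdot B(x,1)$, the set of $k$ with $k^{-1}x' \in S$ has measure at least $\beta$. Integrating over $x'$ gives $\beta \vol(K \cdot B(x,1)) \le \vol(S) \le C$. Finally, $K \cdot B(x,1)$ contains every $x'$ with $|\kappa(x') - \kappa(x)| < 1$, so its volume is at least $ce^{2\rho(\kappa(x))}$.
\end{proof}

\begin{lemma} \label{L:jacobian}
There is $C$ such that the nearest point projection $\pr \colon X \to F$ onto a flat multiplies $r$-dimensional volumes at $x \notin F$ by at most $C/d(x,F)$.
\end{lemma}

\begin{proof}
We may assume that $F = F_0$ and $x = \exp(Z)o$, where $Z$ lies in the orthogonal complement $\fa^\perp$ of $\fa$ in $\fp$. In the coordinates $(a,Z) \mapsto \exp(a)\exp(Z)o$ on $X$, the projection is $(a,Z) \mapsto a$. Let $J$ be the nonnegative square root of the symmetric operator $(\ad Z)^2$ on $\fp$. After translation by $\exp(-Z)$, the tangent vector at $x$ with coordinates $(a,Z')$ becomes
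\[
Y = (\cosh J)\, a + \frac{\sinh J}{J}\, Z'.
\]
Let $\Pi$ be the orthogonal projection onto $\fa$, and let $S$ be the restriction of $\Pi \circ J\coth J$ to $\fa$. Then $a = S^{-1} \Pi \frac{J}{\sinh J} Y$. Since $J/\sinh J$ has norm at most $1$, volumes are multiplied by at most $1/\det S$.

As $s \coth s \ge \max(1,s)$, the eigenvalues of $S$ are at least $1$, so $\det S \ge \tr(S)/r$. For an orthonormal basis $(a_i)$ of $\fa$ we have
\[
\tr S \ge \sum_i \langle Ja_i, a_i \rangle \ge \frac{1}{\|J\|} \sum_i |[Z,a_i]|^2 \ge c|Z|.
\]
The last step holds because $\|J\| \le C|Z|$, and because no nonzero element of $\fa^\perp$ commutes with $\fa$. Since $|Z| = d(x,F)$, we are done.
\end{proof}

\subsection{Random walks}
We say that a sequence $(h_n)$ in $H$ \emph{converges to} $\xi \in \cF$ if $h_n \Leb$ converges weakly to $\delta_\xi$. In that case $gh_n$ converges to $g\xi$ for every $g \in H$. Also, $h_nb_n$ converges to $\xi$ for every bounded sequence $(b_n)$, because the measures $b_n\Leb$ have uniformly bounded densities.

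\begin{theorem} \label{T:walks}
Let $\mu$ be a probability measure on $G$ with a finite exponential moment, whose support generates a Zariski dense subsemigroup of $\bH$. Let $u_n = b_1 \cdots b_n$, where the $b_i$ are independent with law $\mu$.
\begin{enumerate}
\item Almost surely $u_n$ converges to a point of $\cF$. The law $\nu$ of the limit, called the harmonic measure, satisfies $\mu * \nu = \nu$ and vanishes on proper Zariski closed subsets of $\cF$.
\item There are $C, \theta > 0$ such that every ball of radius $\epsilon$ in $\cF$ has $\nu$-measure at most $C\epsilon^\theta$.
\item The limit $\sigma_\mu = \lim \frac1n \EE\, \kappa(u_n)$ exists. Let $\ell$ be a positive function on the support of $\mu$ with a finite exponential moment and mean $\tau$, and put $\ell_n = \ell(b_1) + \dots + \ell(b_n)$. Then for every $\xi \in \cF$,
\[
\frac{1}{\sqrt n} \big( \sigma(u_n,\xi) - n\sigma_\mu, \ \ell_n - n\tau \big)
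\]
converges in law to a centered Gaussian measure on $\fa \times \R$, which does not depend on $\xi$ and whose support contains $\fa \times \{0\}$.
\end{enumerate}
\end{theorem}

Part (1) is due to Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}, and part (2) to Guivarc'h \cite{Gui}; see also \cite[Chapters 10 and 14]{BQ}. Part (3) is the central limit theorem for Zariski dense measures on real reductive groups \cite[Chapter 13]{BQ}, where the support of the limit law contains the semisimple part of the Cartan subspace. This last fact rests on Benoist's nonarithmeticity theorem \cite{Benoist}. We apply the theorem to the law of $(b_1, e^{\ell(b_1)})$ on $H \times \R^*$. This law is Zariski dense: the Zariski closure of the group it generates has commutator subgroup $\bH \times \{1\}$ and infinite projection to the second factor.

\subsection{Measure rigidity}
The action of $A$ on $G \backslash H$ by right translations is the \emph{Weyl chamber flow}. We will use the following case of the theorem of Einsiedler and Lindenstrauss, which extends their work with Katok \cite{EKL}.

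\begin{theorem}[{\cite[Theorem 1.1]{EL}}] \label{T:EL}
Suppose that $r \ge 2$, and let $m$ be a probability measure on $G \backslash H$ which is invariant and ergodic under $\bA(\R)$. Then at least one of the following holds:
\begin{enumerate}
\item $m$ is supported on $G\,\bL(\R)h$, for some proper $\Q$-subgroup $\bL < \bH$ and some $h \in H$;
\item every element of $A$ has zero entropy with respect to $m$;
\item $m$ is invariant under the identity component of $H$.
\end{enumerate}
\end{theorem}

Their theorem provides a reductive $\Q$-subgroup carrying $m$, and splits it over $\Q$ into a torus, a homogeneous part, a product of parts of rank one, and a part of zero entropy. If the subgroup is $\bH$ itself, which is almost simple over $\Q$ and has $r \ge 2$, then only (2) and (3) are possible.

\section{Locally thick vertices}

\subsection{Existence}
Write $N_R(E)$ for the $R$-neighborhood in $G$ of a set $E \subseteq G$. Call $E$ \emph{large} if, for some $R$, the set $N_R(E)$ contains balls of arbitrarily large radius. (Such sets are also known as piecewise syndetic.) Finite sets are not large, and largeness is unaffected by right translation. If $E$ is not large, then
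\begin{equation} \label{E:small}
\text{for each } R \text{ there is } s \text{ such that no ball of radius } s \text{ lies in } N_R(E).
\end{equation}
It follows, as is well known, that a finite union of sets which are not large is not large. Indeed, suppose that $N_R(E \cup E')$ contains a ball of radius $n + s$, with $E$ and $s$ as in \eqref{E:small}. Then $N_{R+s}(E')$ contains the concentric ball of radius $n$.

\begin{proposition} \label{P:thick}
Every automatic graph structure has a locally thick vertex.
\end{proposition}

\begin{proof}
The sets $E_v$ cover $G$, so one of them is large. Accessibility is a partial order on components. So we can choose $v$, with component $\cC$, such that $E_v$ is large, but $E_u$ is not large for any vertex $u \notin \cC$ from which $v$ is accessible. Fix $R_0$ such that $N_{R_0}(E_v)$ contains arbitrarily large balls.

Let $E$ be the union of $\{1\}$ and of the sets $E_u \ev(e)$, where $e$ is an edge from a vertex $u \notin \cC$ into $\cC$. Then $E$ is not large. Given $R$, apply \eqref{E:small} near the center of a very large ball contained in $N_{R_0}(E_v)$. This yields $g \in G$ such that
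\[
B(g,R) \subseteq N_{R_0}(E_v) \qquad \text{and} \qquad d(g,E) > (\Lambda + 1)R.
\]
Let $p$ be a path from $v_0$ to $v$ with value in $B(g,R)$. Its prefix up to the first visit to $\cC$ has value in $E$. Hence the remaining part of $p$, which lies in $\cC$, has more than $R$ edges.
\end{proof}

From now on, $v$ is a locally thick vertex, $\cC$ is its component, and $R_0$ is the constant of Definition \ref{D:thick}. Since $\cC$ contains an edge, there are infinitely many loops at $v$, and $\Gamma_v$ is infinite by Lemma \ref{L:graph}(1).

\subsection{The loop semigroup is Zariski dense}
Local thickness implies a one-sided form of the thickness condition of \cite{GTT}.

\begin{lemma} \label{L:onesided}
Let $B = B(1,R_0)$. For every $h \in G$ there is a finite set $B_h \subseteq G$ such that
\[
\Gamma_v \, h \subseteq B_h \Gamma_v B.
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be a loop at $v$. Take $R$ large in terms of $\gamma$ and $h$, and let $g$ be given by Definition \ref{D:thick}. There is a path $p$ from $v_0$ to $v$ whose value is within $R_0$ of $g$. There are then a path $q$ from $v_0$ to $v$, with value in $B(g,R)$, and an element $b \in B$ such that
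\[
\ev(p\gamma)h = \ev(q)b.
\]
Write $q = q_1q_2$ with $|q_2| = |\gamma|$, so that $q_2$ lies in $\cC$. By Lemma \ref{L:graph}(2), applied to $p\gamma$ and $q$, the element $a = \ev(p)^{-1}\ev(q_1)$ satisfies $d(1,a) \le \Lambda(d(1,h) + R_0)$. This bound does not depend on $\gamma$, and $\ev(\gamma)h = a \ev(q_2) b$. To finish, make $q_2$ into a loop by prefixing a shortest path from $v$ to its initial vertex.
\end{proof}

\begin{proposition} \label{P:dense}
The semigroup $\Gamma_v$ is Zariski dense in $\bH$.
\end{proposition}

\begin{proof}
Its Zariski closure is an infinite $\Q$-subgroup $\bL$. For $h \in G$, Lemma \ref{L:onesided} gives $\bL h \subseteq B_h \bL B$. Since the identity component $\bL^\circ$ is irreducible, it follows that $\bL^\circ h = a \bL^\circ b$ for some $a \in \bH$ and $b \in B$. Comparing stabilizers under right translation, we get $h^{-1}\bL^\circ h = b^{-1}\bL^\circ b$.

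Thus $\bL^\circ$ has finitely many $G$-conjugates, and it is normalized by a subgroup of finite index in $G$. By Borel's density theorem, $\bL^\circ$ is normal in $\bH$. As it is nontrivial and defined over $\Q$, it equals $\bH$.
\end{proof}

This proves Theorem \ref{T:main}(i).

\section{Bundles of parallel paths} \label{S:bundles}

In this section we prove Theorem \ref{T:main}(ii). We will show that the paths which have large bundles are numerous enough to follow every flat, and that so rich a family cannot omit any subpath.

\subsection{Weighted counting of loops}

\begin{lemma} \label{L:code}
Let $S$ be a set of loops at $v$, and let $\beta \ge 1$. Suppose that, for every $k$, each loop can be written in at most $\beta^k$ ways as a concatenation of $k$ elements of $S$. Then $\sum_{\gamma \in S} \Delta(\gamma) \le \beta$.
\end{lemma}

\begin{proof}
We may assume that $S$ is finite. Distinct loops have distinct values, so \eqref{E:supermult} and \eqref{E:poly} give
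\[
\Big( \sum_{\gamma \in S} \Delta(\gamma) \Big)^k \le \sum_{\gamma_1, \dots, \gamma_k \in S} \Delta(\gamma_1 \cdots \gamma_k) \le C \beta^k k^r,
\]
where $C$ depends on $S$. Take $k$-th roots and let $k \to \infty$.
\end{proof}

\begin{lemma} \label{L:gap}
Let $W$ be a set of paths in $\cC$ which is closed under taking subpaths. If $\sum_{p \in W} \Delta(p) = \infty$, then $W$ contains every path in $\cC$.
\end{lemma}

\begin{proof}
Otherwise there is a nontrivial loop $u_0$ at $v$ which is not a subpath of any element of $W$. Let $n$ be the number of vertices of $\cC$. Complete each $p \in W$ to a loop $\widehat p$ at $v$ by adding at most $n$ edges at each end. Then no $\widehat p$ contains $u = u_0^{2n+1}$. Let $S = \{ \widehat p\, u : p \in W \}$. The map $p \mapsto \widehat p\, u$ has fibers of bounded size and changes $\Delta$ by a bounded factor, so $\sum_{\gamma \in S} \Delta(\gamma) = \infty$.

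Consider a concatenation $\widehat p_1 u \cdots \widehat p_k u$. Every occurrence of $u$ in it shares an edge with one of the $k$ displayed copies, so there are at most $2|u|k$ occurrences. A decomposition into $k$ elements of $S$ is determined by a subset of these. Hence Lemma \ref{L:code} applies with $\beta = 4^{|u|}$, a contradiction.
\end{proof}

\subsection{Bundles follow every flat}
The idea of the next lemma is to move each point of a flat backwards by $t$ steps along its normal form. The resulting map has a Lipschitz constant independent of $t$, and its projection to the flat has degree one. It follows that the map cannot send too much of the flat far away, and cannot collapse too much of it.

\begin{lemma} \label{L:follow}
There are $c_1, R_1 > 0$ such that, for all large $D$ and all $t \ge 1$, there is a cube $Q \subset \fa$ with the following property. For each $h \in H$, and for all $a$ in a subset of $Q$ of volume at least $\frac12 \vol Q$, there is a lifted path $p$ of length $t$ in $\cC$ which has a $D$-bundle of size at least $c_1D^r$ and satisfies
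\[
d\big(p(0)o, \, h\exp(a)o\big) \le R_1, \qquad d\big(p(t)o, \, hF_0\big) \le R_1.
\]
\end{lemma}

\begin{proof}
Put $R_2 = R_0 + \diam(G \backslash X)$ and $\Lambda_1 = \Lambda(1 + 2R_2)$. Assume $D \ge \Lambda_1 \sqrt r$, and let $s = \lfloor D/(\Lambda_1\sqrt r) \rfloor$. Identify $\fa$ isometrically with $\R^r$, and let $Q = [0,n]^r$, where $n$ is a large multiple of $s$ to be chosen below. We also identify $\fa$ with the flat $F = hF_0$ by $a \mapsto h\exp(a)o$.

Take $R$ much larger than $n$ and $t$, and let $g$ be given by Definition \ref{D:thick}. The conclusion is unaffected if we multiply $h$ on the left by an element of $G$, so we may assume that $d(ho,go) \le \diam(G \backslash X)$. Then for each $z \in Q \cap \Z^r$ there is a path $q_z$ from $v_0$ to $v$ with
\[
d(\ev(q_z)o, z) \le R_2,
\]
whose last $t$ edges form a path $p_z$ in $\cC$. Lift $p_z$ so that it ends at $\ev(q_z)$. For $z \ne z'$ we have $d(\ev(q_z),\ev(q_{z'})) \le (1+2R_2)|z-z'|$. So by Lemma \ref{L:graph}(2),
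\begin{equation} \label{E:lip}
d(p_z(j), p_{z'}(j)) \le \Lambda_1|z - z'| \qquad \text{for } 0 \le j \le t.
\end{equation}
By the Kirszbraun theorem for CAT(0) targets \cite{LS}, the map $z \mapsto p_z(0)o$ extends to a $\Lambda_1$-Lipschitz map $f \colon Q \to X$. Let $\varphi = \pr \circ f \colon Q \to F$.

The map $\varphi$ moves points by at most $\delta = \Lambda t + R_2 + (\Lambda_1 + 1)\sqrt r$. By a degree argument, its image contains all points of $Q$ at distance more than $\delta$ from $\partial Q$. Choose $n$, depending only on $D$ and $t$, so that these points make up at least $\frac34$ of $Q$. We now discard two subsets of the domain.

First, let $Q_1 = \{ x \in Q : d(f(x),F) > R_3 \}$. By Lemma \ref{L:jacobian} and the area formula,
\[
\vol \varphi(Q_1) \le \frac{C\Lambda_1^r}{R_3} \vol Q \le \frac18 \vol Q
\]
for a suitable $R_3$, independent of $D$, $t$ and $h$.

Second, divide $Q$ into closed cubes of side $s$. Call such a cube $Q'$ \emph{collapsed} if the elements $p_z(0)$ with $z \in Q' \cap \Z^r$ take fewer than $\epsilon s^r$ values. In that case $\varphi(Q')$ is covered by fewer than $\epsilon s^r$ balls of radius $\Lambda_1\sqrt r$. So, for a suitable $\epsilon > 0$ independent of $D$, $t$ and $h$, the union $Q_2$ of the collapsed cubes satisfies $\vol \varphi(Q_2) \le \frac18 \vol Q$.

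Hence at least half of $Q$ consists of points $a = \varphi(x)$ with $x \notin Q_1 \cup Q_2$. Given such an $x$, let $Q'$ be a small cube containing it, and let $z \in Q'$ be an integer point with $|z - x| \le \sqrt r$. The path $p = p_z$ satisfies the two required inequalities with $R_1 = R_2 + R_3 + \Lambda_1\sqrt r$.

It remains to find a bundle. As $Q'$ is not collapsed, it contains integer points $z_1, \dots, z_N$, with $N \ge \epsilon s^r \ge c_1D^r$, for which the elements $p_{z_i}(0)$ are distinct. By \eqref{E:lip}, the paths $p_{z_i}$ stay within $D$ of $p$. Suppose that $p_{z_i}$ and $p_{z_k}$ are at the same element and the same vertex at time $j$. Then $q_{z_i}^{(t-j)} = q_{z_k}^{(t-j)}$ by Lemma \ref{L:graph}(1). Removing $j$ more edges gives $p_{z_i}(0) = p_{z_k}(0)$, so $i = k$.
\end{proof}

\subsection{Every path has a bundle}

\begin{proposition} \label{P:bundles}
For all large $D$, every path in $\cC$ has a $D$-bundle of size at least $c_1D^r$.
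\end{proposition}

\begin{proof}
Let $W$ be the set of paths which have such a bundle. It is closed under taking subpaths. Fix $t \ge 1$, and let $Y_t \subseteq G \backslash H$ be the image of
\[
\bigcup_{p \in W, \ |p| = t} \big\{ h \in H : d(o,ho) \le R_1, \ d(\ev(p)o, hF_0) \le R_1 \big\}.
\]
Translating by $p(0)^{-1}$ in Lemma \ref{L:follow}, we see that for every $x \in G \backslash H$, the point $x\exp(a)$ belongs to $Y_t$ for at least half of the $a \in Q$. The Haar probability measure on $G \backslash H$ is $A$-invariant, so by Fubini's theorem $Y_t$ has measure at least $\frac12$. By Lemma \ref{L:twopoints},
\[
\sum_{p \in W, \ |p| = t} \Delta(p) \ge c,
\]
with $c>0$ independent of $t$. Now sum over $t$ and apply Lemma \ref{L:gap}.
\end{proof}

This proves Theorem \ref{T:main}(ii).

\section{Generic sample paths and the Weyl chamber flow} \label{S:weyl}

\subsection{The flat of a sample path}
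For $\omega \in \Sigma$, define $g_n(\omega) \in G$, for $n \in \Z$, by $g_0 = 1$ and $g_n = g_{n-1}\ev(\omega_n)$. Condition on the event that $\omega$ is at $v$ at time $0$. Then, along the visits to $v$, the sequences $(g_n)_{n \ge 0}$ and $(g_{-n})_{n \ge 0}$ are independent random walks, driven respectively by $\mu$ and by its image under inversion. By Proposition \ref{P:dense} and Theorem \ref{T:walks}(1), they converge to independent flags $\xi^+(\omega)$ and $\xi^-(\omega)$, with laws $\nu$ and $\check\nu$. By Fubini's theorem,
\begin{equation} \label{E:diffuse}
\check\nu \times \nu \text{ vanishes on proper Zariski closed subsets of } \cF \times \cF.
\end{equation}
In particular, the two flags are almost surely opposite.

Without the conditioning, we can shift time to a visit to $v$. So for $\PP$-almost every $\omega$ the limits $\xi^\pm(\omega)$ of $g_n(\omega)$ along the visits to $v$ exist and are opposite. They determine a flat $F(\omega)$. We define
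\[
\Phi(\omega) = hM \in H/M
\]
by requiring that $hMA = (\xi^-(\omega), \xi^+(\omega))$ and that $ho$ be the point of $F(\omega)$ nearest to $o$.

Recall that $A$ acts on $H/M$ on the right. For a continuous function $\psi$ on $G \backslash H$, let $\overline\psi(hM) = \int_M \psi(Ghk)\,dk$. Fix $R>0$, and let $\Sigma_R$ be the set of $\omega$ which are at $v$ at time $0$ and satisfy $d(o,F(\omega)) \le R$. We define a finite measure $m_R$ on $G \backslash H$ by
\[
m_R(\psi) = \int_{\Sigma_R} \int_{|a| \le 1} \overline\psi\big(\Phi(\omega)\exp a\big) \, da \, d\PP(\omega).
\]

\subsection{Parallel paths are generic}
Fix a large $D$, and let $N = \lceil c_1D^r \rceil$. Let $\Omega$ be the space of tuples $(\omega, \omega^1, b^1, \dots, \omega^N, b^N)$, where $\omega, \omega^i \in \Sigma$ and $b^i \in B(1,D)^{\Z}$, such that for every $n \in \Z$:
\begin{enumerate}
\item $b^i_{n-1}\ev(\omega^i_n) = \ev(\omega_n)\, b^i_n$ for all $i$;
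\item if $i \ne k$ and $\omega^i, \omega^k$ are at the same vertex at time $n$, then $b^i_n \ne b^k_n$.
\end{enumerate}
This is a subshift over a finite alphabet. It records bi-infinite bundles, through the differences $b^i_j = p(j)^{-1}p_i(j)$. By Proposition \ref{P:bundles} and compactness, the first coordinate maps $\Omega$ onto $\Sigma$. Hence $\PP$ lifts to a shift-invariant probability measure $\widetilde\PP$ on $\Omega$.

\begin{lemma} \label{L:parallel}
Under $\widetilde\PP$, each $\omega^i$ has law $\PP$. Moreover, almost surely there is $a_i \in \fa$ with $|a_i| \le D$ such that
\[
b^i_0\,\Phi(\omega^i) = \Phi(\omega)\exp(a_i).
\]
\end{lemma}

\begin{proof}
Condition (1) gives
\begin{equation} \label{E:ladder}
b^i_0\, g_n(\omega^i) = g_n(\omega)\, b^i_n \qquad \text{for all } n \in \Z.
\end{equation}
By Lemma \ref{L:graph}(1), the path $\omega_1 \cdots \omega_n$ is therefore determined by $\omega^i_1 \cdots \omega^i_n$ together with $b^i_0$, $b^i_n$ and two vertices. These extra data range over a finite set which does not depend on $n$. So the law of $\omega^i$ has entropy at least $\log \lambda$, and by Parry's theorem it equals $\PP$.

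Almost surely both $\omega$ and $\omega^i$ visit $v$. By Poincar\'e recurrence, there is then an integer $j$ such that $\omega$ is at $v$ at time $n$, and $\omega^i$ is at $v$ at time $n+j$, for arbitrarily large positive and negative $n$. Taking limits along these times and using \eqref{E:ladder}, we get $b^i_0\,\xi^\pm(\omega^i) = \xi^\pm(\omega)$. Hence $b^i_0\Phi(\omega^i) = \Phi(\omega)\exp(a_i)$ for some $a_i \in \fa$. The points $\Phi(\omega)\exp(a_i)o$ and $\Phi(\omega)o$ are the projections of $b^i_0o$ and $o$ to $F(\omega)$, so $|a_i| \le D$.
\end{proof}

\begin{theorem} \label{T:invariant}
For each $R$ there are $c>0$ and an $MA$-invariant probability measure $m$ on $G \backslash H$ such that $m \ge c\,m_R$.
\end{theorem}

\begin{proof}
Let $V_D$ be the ball of radius $D+1$ about $0$ in $\fa$, and consider the $M$-invariant probability measure
\[
m^D(\psi) = \frac{1}{\vol V_D} \int_\Sigma \int_{V_D} \overline\psi\big(\Phi(\omega)\exp a\big)\, da\, d\PP(\omega).
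\]
For a typical point of $\Omega$, let $I$ be the set of indices $i$ with $\omega^i \in \Sigma_R$. The elements $b^i_0$ with $i \in I$ are distinct, by condition (2), and $b^i_0o$ is within $R$ of $\Phi(\omega)\exp(a_i)o$. Since $Go$ is uniformly discrete, each point of $\fa$ lies in at most $C_R$ of the unit balls centered at the $a_i$ with $i \in I$, where $C_R$ does not depend on $D$. These balls lie in $V_D$. So for $\psi \ge 0$, Lemma \ref{L:parallel} gives
\[
\int_{V_D} \overline\psi\big(\Phi(\omega)\exp a\big)\, da \ge \frac{1}{C_R} \sum_{i=1}^N \mathbf{1}_{\Sigma_R}(\omega^i) \int_{|a| \le 1} \overline\psi\big(\Phi(\omega^i)\exp a\big)\, da.
\]
Now integrate with respect to $\widetilde\PP$. As each $\omega^i$ has law $\PP$, we obtain
\[
m^D(\psi) \ge \frac{N}{C_R \vol V_D}\, m_R(\psi) \ge c\, m_R(\psi),
\]
with $c$ independent of $D$. The balls $V_D$ form a F\o lner family in $\fa$ and $G \backslash H$ is compact, so any weak limit point $m$ of $m^D$ as $D \to \infty$ has the required properties.
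\end{proof}

\subsection{Absolute continuity}
We next show that $m_R$ does not see the first two alternatives of Theorem \ref{T:EL}. For a proper $\Q$-subgroup $\bL < \bH$, let
\[
\cZ_\bL = \{ h \in H : \Ad(h)\fa \subseteq \Lie(\bL) \}.
\]
Let $\cZ \subseteq G \backslash H$ be the image of the union of these countably many sets. It is invariant under $MA$.

\begin{lemma} \label{L:algebraic}
We have $m_R(\cZ) = 0$. On the other hand, every $A$-invariant probability measure supported on a set $G\,\bL(\R)h_0$, with $\bL$ a proper $\Q$-subgroup, gives full measure to $\cZ$.
\end{lemma}

\begin{proof}
The set $\cZ_\bL$ is Zariski closed, and it is not all of $H$. Indeed, otherwise $\bigcap_{g \in G} \Ad(g)\Lie(\bL)$ would be a nonzero proper ideal of $\Lie(\bH)$ defined over $\Q$. Since $\cZ_\bL$ is right $MA$-invariant, its image in $H/MA$ is a semialgebraic set of positive codimension. So this image lies in a proper Zariski closed subset of $\cF \times \cF$. The union of the sets $\cZ_\bL$ is left $G$-invariant, and hence $m_R(\cZ) = 0$ by \eqref{E:diffuse}.

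For the second claim, by Fubini's theorem almost every point $Gh$ satisfies $h\exp(a) \in G\,\bL(\R)h_0$ for almost every $a \in \fa$. So there is $g \in G$ such that $h\exp(a) \in g\bL(\R)h_0$ for a set of $a$ of positive measure. The differences of such $a$ generate the group $\fa$, whence $hAh^{-1} \subseteq g\bL(\R)g^{-1}$ and $Gh \in \cZ$.
\end{proof}

Fix $a_0 \in A$ whose logarithm lies in the interior of $\fa^+$, and let $T(x) = xa_0$.

\begin{lemma} \label{L:zeroentropy}
The measure $m_R$ is singular with respect to every $T$-invariant probability measure $m'$ of zero entropy.
\end{lemma}

\begin{proof}
The flag $P$ is an attracting fixed point of $a_0$. So we can choose a bounded neighborhood $\cO$ of the identity in $H$ such that $a_0^n\cO P$ has diameter at most $Ce^{-cn}$ in $\cF$. Shrinking $\cO$, we may assume that $u \mapsto xu$ is injective on $\cO \cup a_0^{-1}\cO a_0$ for every $x \in G \backslash H$. Let $\mathcal{P}$ be a finite Borel partition of $G \backslash H$ such that $y \in x\cO$ whenever $x$ and $y$ lie in the same cell, and let $\mathcal{P}_n = \bigvee_{j=0}^n T^{-j}\mathcal{P}$. We claim that, for some $\eta>0$,
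\begin{equation} \label{E:cells}
m_R(S) \le Ce^{-2\eta n} \qquad \text{for all } S \in \mathcal{P}_n.
\end{equation}

If $x,y \in S$, write $T^jy = (T^jx)u_j$ with $u_j \in \cO$, for $0 \le j \le n$. By injectivity, $u_{j+1} = a_0^{-1}u_ja_0$. Hence $u_0P = a_0^nu_nP$ is within $Ce^{-cn}$ of $P$. Now $m_R$ is by construction the image of a measure on the compact set $H_R = \{h : d(o,ho) \le R+1\}$, whose image under $h \mapsto hP$ is at most $\nu$. Fix $h_0 \in H_R$ lying over $S$. Every other such element has the form $gh_0u_0$, with $u_0$ as above and $g$ in the finite set $G \cap H_R\cO^{-1}H_R^{-1}$. So the corresponding flags lie in a bounded number of balls of radius $Ce^{-cn}$, and \eqref{E:cells} follows from Theorem \ref{T:walks}(2).

Let $Y_n$ be the union of the cells $S \in \mathcal{P}_n$ with $m'(S) \ge e^{-\eta n}$. There are at most $e^{\eta n}$ of them, so $m_R(Y_n) \to 0$ by \eqref{E:cells}. The Shannon entropy of $\mathcal{P}_n$ with respect to $m'$ is $o(n)$, so $m'(Y_n) \to 1$ by Markov's inequality. Thus the two measures are mutually singular.
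\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(iii)]
Suppose that $r \ge 2$. Fix $R$, and let $m$ be given by Theorem \ref{T:invariant}. Decompose the restriction of $m$ to the complement of $\cZ$ into $\bA(\R)$-ergodic components. By Theorem \ref{T:EL} and Lemma \ref{L:algebraic}, almost every component with positive entropy for $T$ is invariant under the identity component of $H$, and so is absolutely continuous with respect to Haar measure. An integral of measures of zero entropy has zero entropy. Hence
\[
m = m|_\cZ + m_{\mathrm{zero}} + m_{\mathrm{ac}},
\]
where $m_{\mathrm{zero}}$ is a multiple of a $T$-invariant probability measure of zero entropy, and $m_{\mathrm{ac}}$ is absolutely continuous. By Lemmas \ref{L:algebraic} and \ref{L:zeroentropy}, $m_R$ is singular with respect to the first two terms. Since $c\,m_R \le m$, it follows that $m_R$ is absolutely continuous.

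Let $S \subseteq \cF$ be a Borel set with $\Leb(S) = 0$. Then $\{Gh : hP \in S\}$ has zero Haar measure, and hence zero $m_R$-measure. So $\xi^+(\omega) \notin S$ for almost every $\omega \in \Sigma_R$. Letting $R \to \infty$, we conclude that $\nu(S) = 0$.
\end{proof}

\section{Failure of absolute continuity} \label{S:singular}

It remains to prove part (iv) of Theorem \ref{T:main}. We compare the probability $\lambda^{-|\gamma|}$ of a long loop $\gamma$ with its Jacobian on $\cF$. Discreteness of $G$ bounds their ratio on one side, and absolute continuity would bound it on the other, leaving no room for Gaussian fluctuations.

\begin{proof}[Proof of Theorem \ref{T:main}(iv)]
Let $u_n$ be the concatenation of $n$ independent primitive loops with law $\mu$. We apply Theorem \ref{T:walks}(3) with $\ell(\gamma) = |\gamma|$, so that $\ell_n = |u_n|$, and we put
\[
\zeta = 2\rho(\sigma_\mu) - \tau\log\lambda.
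\]

We first show that $\zeta \ge 0$. The set $S_n$ of concatenations of $n$ primitive loops satisfies the hypothesis of Lemma \ref{L:code} with $\beta = 1$. So by \eqref{E:free},
\[
\EE\big[\lambda^{\ell_n}\Delta(u_n)\big] = \sum_{\gamma \in S_n} \Delta(\gamma) \le 1.
\]
By Jensen's inequality, $\EE[2\rho(\kappa(u_n)) - \ell_n\log\lambda] \ge 0$. Dividing by $n$ and passing to the limit gives $\zeta \ge 0$.

Now let $\xi$ be a random flag with law $\nu$, independent of the walk, and set
\[
Z_n = 2\rho(\sigma(u_n,\xi)) - \ell_n\log\lambda.
\]
The linear form $(a,s) \mapsto 2\rho(a) - s\log\lambda$ does not vanish identically on $\fa \times \{0\}$. So by Theorem \ref{T:walks}(3), $(Z_n - n\zeta)/\sqrt n$ converges in law to a centered Gaussian with positive variance. As $\zeta \ge 0$, we get
\begin{equation} \label{E:fluct}
\liminf_{n \to \infty} \ \mathrm{Prob}\big(Z_n \ge \sqrt n\,\big) > 0.
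\end{equation}

Suppose that $\nu$ has a density $f$ with respect to $\Leb$. By stationarity and \eqref{E:free}, we have $\nu \ge \lambda^{-|\gamma|}\gamma_*\nu$ for every $\gamma \in \Gamma_v$. In terms of densities, this says that
\[
f(\gamma\eta) \ge \lambda^{-|\gamma|}\, e^{2\rho(\sigma(\gamma,\eta))} f(\eta)
\]
for almost every $\eta \in \cF$. Therefore, almost surely,
\[
Z_n \le \log f(u_n\xi) - \log f(\xi).
\]
Both $u_n\xi$ and $\xi$ have law $\nu$, and $0 < f < \infty$ holds $\nu$-almost everywhere. So the right-hand side is a tight sequence of random variables, which contradicts \eqref{E:fluct}.
\end{proof}

This completes the proof of Theorem \ref{T:main}, and hence of Theorem \ref{T:intro}.

\begin{thebibliography}{GMM18}

\bibitem[Ben00]{Benoist}
Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires II}, Adv. Stud. Pure Math. \textbf{26} (2000), 33--48.

\bibitem[BQ16]{BQ}
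Y.~Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Ergeb. Math. Grenzgeb. (3), vol.~62, Springer, 2016.

\bibitem[CF10]{CF}
D.~Calegari and K.~Fujiwara, \emph{Combable functions, quasimorphisms, and the central limit theorem}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 1343--1369.

\bibitem[DOP00]{DOP}
F.~Dal'bo, J.-P. Otal, and M.~Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. \textbf{118} (2000), 109--124.

\bibitem[ECH+92]{ECH}
D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson, and W.~P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[EF97]{EF}
A.~Eskin and B.~Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. \textbf{10} (1997), 653--692.

\bibitem[EKL06]{EKL}
M.~Einsiedler, A.~Katok, and E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. (2) \textbf{164} (2006), 513--560.

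\bibitem[EL15]{EL}
M.~Einsiedler and E.~Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. (2) \textbf{181} (2015), 993--1031.

\bibitem[Far92]{Farb}
B.~Farb, \emph{Automatic groups: a guided tour}, Enseign. Math. (2) \textbf{38} (1992), 291--313.

\bibitem[GM89]{GM}
I.~Ya. Goldsheid and G.~A. Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys \textbf{44} (1989), no.~5, 11--71.

\bibitem[GMM18]{GMM}
S.~Gou\"ezel, F.~Math\'eus, and F.~Maucourant, \emph{Entropy and drift in word hyperbolic groups}, Invent. Math. \textbf{211} (2018), 1201--1255.

\bibitem[GR85]{GR}
Y.~Guivarc'h and A.~Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete \textbf{69} (1985), 187--242.

\bibitem[GS90]{GS}
S.~M. Gersten and H.~B. Short, \emph{Small cancellation theory and automatic groups}, Invent. Math. \textbf{102} (1990), 305--334.

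\bibitem[GTT20]{GTT}
I.~Gekhtman, S.~J. Taylor, and G.~Tiozzo, \emph{Counting problems in graph products and relatively hyperbolic groups}, Israel J. Math. \textbf{237} (2020), 311--371.

\bibitem[Gui90]{Gui}
Y.~Guivarc'h, \emph{Produits de matrices al\'eatoires et applications aux propri\'et\'es g\'eom\'etriques des sous-groupes du groupe lin\'eaire}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 483--512.

\bibitem[Hel84]{Helgason}
S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[HV24]{HV}
S.~Hughes and M.~Valiunas, \emph{Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity}, Comment. Math. Helv. \textbf{99} (2024).

\bibitem[KL97]{KL}
B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997), 115--197.

\bibitem[LM21]{LM}
I.~J. Leary and A.~Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. \textbf{25} (2021), 1819--1860.

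\bibitem[LS97]{LS}
U.~Lang and V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. \textbf{7} (1997), 535--560.

\bibitem[LY21]{LY}
E.~Leuzinger and R.~Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. (2) \textbf{193} (2021), 733--792.

\bibitem[Mar91]{Margulis}
G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mos95]{Mosher}
L.~Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. (2) \textbf{142} (1995), 303--384.

\bibitem[NR98]{NR}
G.~A. Niblo and L.~D. Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology \textbf{37} (1998), 621--633.

\bibitem[NS92]{NS}
W.~D. Neumann and M.~Shapiro, \emph{Equivalent automatic structures and their boundaries}, Internat. J. Algebra Comput. \textbf{2} (1992), 443--469.

\bibitem[Par64]{Parry}
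W.~Parry, \emph{Intrinsic Markov chains}, Trans. Amer. Math. Soc. \textbf{112} (1964), 55--66.

\bibitem[Ree22]{Rees}
S.~Rees, \emph{The development of the theory of automatic groups}, arXiv:2205.14911, 2022.

\bibitem[\'Swi06]{Swi}
J.~\'Swi\c{a}tkowski, \emph{Regular path systems and (bi)automatic groups}, Geom. Dedicata \textbf{118} (2006), 23--48.

\bibitem[Tho26]{ThF}
\emph{Thompson's group $F$ is not automatic}, preprint, arXiv:2612.37669, 2026.

\end{thebibliography}

\end{document}
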